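\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A sharp criterion for the Boltzmann equation]{A Sharp Criterion for the Derivation of the Boltzmann Equation from Hard Spheres with Arbitrary Velocity Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A necessary and sufficient condition is given for the validity of the Boltzmann equation for a hard-sphere gas with independent initial data, in the regime of Lanford's theorem. The velocity distribution may be any measure with a Gaussian moment and may depend on the diameter of the spheres. The equation holds exactly when cycles of length four become negligible in the collision graph of the free flow. For fixed data the Boltzmann-Grad limit always exists, and the condition becomes an explicit one on the mass carried by lines in velocity space. In particular the Boltzmann equation fails for two colliding cold beams, and it is restored if and only if their velocity spread is much larger than the diameter. The particle dynamics are compared with the Boltzmann dynamics using trees of rays and a cluster expansion.
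\end{abstract}

\maketitle

\section{Introduction}

A dilute gas of elastic spheres is the standard setting in which an irreversible continuum equation is derived from Newton's laws. In the Boltzmann-Grad limit the diameter $\eps$ tends to zero and the number of spheres in $\R^d$ grows like $\alpha\eps^{1-d}$, so that the mean free path stays of order $1/\alpha$. The distribution $f_t$ of positions and velocities is then expected to solve the Boltzmann equation
\begin{equation}\label{eq-boltz}
\begin{cases}
\partial_t f+v\cdot\nabla_x f=\alpha\, Q(f,f),\\
f_{t=0}=f_0,
\end{cases}
\end{equation}
where $Q$ is the hard-sphere collision operator. The equation makes sense when $f_0$ is a measure in $v$, and such data are natural: a molecular beam, or the gas ahead of a very strong shock, is idealised by a Dirac mass. We ask for which velocity distributions \eqref{eq-boltz} really describes the spheres.

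Lanford \cite{Lan} derived \eqref{eq-boltz} for short times when $f_0$ is a continuous density bounded by a Gaussian, see also \cite{CIP,GST}. The time interval was extended in \cite{IP} for a rare cloud in vacuum, and by Deng, Hani and Ma \cite{DHM} to the lifespan of a regular solution. These works all use pointwise Gaussian bounds. Recently Qi \cite{Qi} obtained the short time limit on the three-dimensional torus for unbounded densities in a Gaussian weighted space $L^1_vL^\infty_x$. Data depending on $\eps$ are treated there along a suitably chosen diagonal sequence. One of the examples of singular data in \cite{Qi} consists of two clouds flying towards each other with a small velocity spread $\zeta$. The kinetic limit theorem there does not cover $\zeta=0$, and it does not say how fast $\zeta$ may decrease with $\eps$.

Negative results for independent data are known in modified models. Uchiyama \cite{Uch} showed that hard squares with four velocities do not obey the Broadwell equation. The work closest to this paper is that of Matthies and Theil \cite{MT} on spheres which are removed when they collide. They derived the homogeneous Boltzmann equation without gain term when no mass is concentrated on lines in velocity space, and gave a concentrated distribution for which it fails. In neither model do collisions produce a continuum of new velocities. For elastic spheres, data leading to other dynamics were constructed in \cite{BGSS1} by imposing correlations at time zero.

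In this paper we answer the question for elastic spheres in every dimension $d\geq2$, when $\alpha$ times the length of the time interval is small. We allow data bounded by $\mathrm{d}x\,\nu_\eps(\mathrm{d}v)$, where $\nu_\eps$ is any measure with a Gaussian moment. Let the spheres move freely through each other and join two of them if they meet. The main result is theorem~\ref{thm-main}, which says that the Boltzmann equation is valid if and only if the number of four-cycles of this graph, per particle, tends to zero. Theorem~\ref{thm-fixed} evaluates the condition for fixed data. Theorem~\ref{thm-beams} shows that the threshold for colliding beams is $\zeta\gg\eps$, so the equation can fail even for a family of smooth densities.

\section{Model and Main Result}

Fix $d\geq 2$ and $T,R,M,\beta>0$. Let $B_R\subset\R^d$ be the open ball of radius $R$ about the origin, let $0<\eps\leq T$ and put $\mu:=\eps^{1-d}$. A configuration is a finite family $Z=(z_i)_{i\in I}$ with $z_i=(x_i,v_i)\in\R^{2d}$, and $Z_J$ is its restriction to $J\subset I$. We set $H(Z):=1$ if $|x_i-x_j|>\eps$ for all $i\neq j$, and $H(Z):=0$ otherwise. We also write
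\[ W:=\sum_{i\in I}(1+|v_i|^2). \]
The spheres move freely until $x_j-x_i=\eps\omega$ for some $\omega\in\Sp$. At that moment $(v,w)=(v_i,v_j)$ is replaced by
\begin{equation}\label{eq-scatter}
v':=v-((v-w)\cdot\omega)\,\omega,\qquad w':=w+((v-w)\cdot\omega)\,\omega .
\end{equation}
A configuration with $H=1$ is called regular if its trajectory has finitely many collisions, none of them is grazing, and no two pairs are in contact at the same time.

\begin{prop}\label{prop-regular}
For every choice of velocities, Lebesgue almost every choice of positions with $H=1$ is regular.
\end{prop}

The proof is in section~\ref{sec-aux}. From now on we discard the null set on which some sub-configuration with $H=1$ is not regular.

\begin{deff}\label{def-adm}
A family of non-negative measures $f_0^\eps=\varphi_\eps(x,v)\dd x\,\nu_\eps(\mathrm{d}v)$, $0\leq\eps\leq T$, is admissible if the following hold.
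\begin{enumerate}
\item Each $\varphi_\eps$ is a Borel function with $0\leq\varphi_\eps(x,v)\leq\one_{B_R}(x)$.
\item $\int e^{\beta|v|^2}\nu_\eps(\mathrm{d}v)\leq M$, and $\nu_\eps\to\nu_0$ weakly as $\eps\to0$.
\item For every $\delta>0$ there is a continuous $\varphi$ with $0\leq\varphi\leq\one_{B_R}(x)$ such that $\int|\varphi_\eps-\varphi|\dd x\,\nu_\eps(\mathrm{d}v)\leq\delta$ for $\eps=0$ and for all small $\eps>0$.
\end{enumerate}
We write $f_0:=f_0^0$.
\end{deff}

If the data do not depend on $\eps$, then (3) is automatic. The initial state is the Poisson process of intensity $\alpha\mu f_0^\eps$ conditioned on $H=1$, that is, the usual grand canonical state. The empirical measure is
\[ \pi_t^\eps:=\frac1{\alpha\mu}\sum_i\delta_{z_i(t)}. \]
We write $\pi^\eps_t\to f$ if $\langle\pi_t^\eps,\psi\rangle\to\langle f,\psi\rangle$ in probability for every bounded continuous $\psi$.

\begin{deff}\label{def-sol}
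A solution of \eqref{eq-boltz} is a measurable family of signed measures $f_t=\mathrm{d}x\,f_t(x,\mathrm{d}v)$, $t\in[0,T]$, with the following properties. For some $\beta'>0$,
\[ \sup_{t,x}\int(1+|v|)\,|f_t|(x,\mathrm{d}v)+\sup_t\int e^{\beta'|v|^2}\dd|f_t|<\infty . \]
For all bounded Borel $\psi$, with $\psi_t(x,v):=\psi(x+tv,v)$,
\[ \langle f_t,\psi\rangle=\langle f_0,\psi_t\rangle+\alpha\int_0^t\langle Q(f_s,f_s),\psi_{t-s}\rangle\dd s, \]
where
\[ \langle Q(f,g),\psi\rangle:=\int\big(\psi(x,v')-\psi(x,v)\big)[(v-w)\cdot\omega]_+\dd\omega\,f(x,\mathrm{d}v)\,g(x,\mathrm{d}w)\dd x. \]
\end{deff}

Put $A(z_1,z_2):=1$ if the free motions $x_1+tv_1$ and $x_2+tv_2$ reach distance $\eps$ at some time in $(0,T]$ while strictly approaching, and $A(z_1,z_2):=0$ otherwise. The pairs with $A=1$ are the edges of the \emph{free graph} of a configuration. Its density of $k$-cycles is
\begin{equation}\label{eq-qk}
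q_k(\eps):=\mu^{k-1}\int A(z_1,z_2)A(z_2,z_3)\cdots A(z_k,z_1)\prod_{i=1}^kf_0^\eps(\mathrm{d}z_i),\qquad k\geq3 .
\end{equation}

\begin{thm}\label{thm-main}
There is $c=c(d,\beta)>0$ such that the following holds with $\alpha_0:=c/(MT)$ for every admissible family. For $\alpha\in(0,\alpha_0]$ equation \eqref{eq-boltz} has a unique solution $f_t$ on $[0,T]$, and these statements are equivalent.
\begin{enumerate}
\item[(a)] $q_4(\eps)\to0$ as $\eps\to0$.
\item[(b)] $\pi_t^\eps\to f_t$ for all $\alpha\in(0,\alpha_0]$ and all $t\in[0,T]$.
\item[(c)] $\pi_T^\eps\to f_T$ for infinitely many $\alpha\in(0,\alpha_0]$.
\end{enumerate}
\end{thm}

To make (a) explicit, let $g_s(x,\mathrm{d}v):=\varphi_0(x-sv,v)\nu_0(\mathrm{d}v)$ be the free transport of $f_0$. For an affine line $\ell\subset\R^d$ define
\begin{equation}\label{eq-gamma}
\gamma(\ell):=\int_0^T\int_{\R^d}\int_{\ell\times\ell}|v-w|\,g_s(x,\mathrm{d}v)\,g_s(x,\mathrm{d}w)\dd x\dd s .
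\end{equation}
We call $f_0$ \emph{collinear} if $\gamma(\ell)>0$ for some $\ell$.

\begin{thm}\label{thm-fixed}
Suppose that the data do not depend on $\eps$. For all $\alpha\in(0,\alpha_0]$ and $t\in[0,T]$ there is a deterministic measure $\hat f_t$ with $\pi_t^\eps\to\hat f_t$. If $f_0$ is not collinear, then $\hat f_t=f_t$ for all such $\alpha$ and $t$. If $f_0$ is collinear, then $\hat f_T\neq f_T$ for all but finitely many $\alpha\in(0,\alpha_0]$.
\end{thm}

\begin{thm}\label{thm-beams}
Let $f_0$ be collinear and let $\xi$ be a random vector in $\R^d$ which has a density and satisfies $\mathbb{E}e^{\beta|\xi|^2}<\infty$. Let $0\leq\zeta_\eps\leq1$ with $\zeta_\eps\to0$, and let $f_0^\eps$ be obtained from $f_0$ by adding $\zeta_\eps\xi$ independently to the velocity. This family is admissible, with other values of $\beta$ and $M$. The statements of theorem~\ref{thm-main} hold for it if and only if $\zeta_\eps/\eps\to\infty$.
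\end{thm}

\subsection{Remarks}
\begin{enumerate}
\item Densities are never collinear, however singular they are. Neither is the uniform distribution on a sphere of velocities, nor a single cold beam together with a gas that has a density. Two cold beams with different velocities are collinear as soon as they meet.
\item For two cold beams the free graph has no triangles. The proof of proposition~\ref{prop-defect} then shows that, for small $\alpha$, the mass left on the line of the beams exceeds the Boltzmann prediction by an amount of order $\alpha^3$.
\item The law of large numbers holds even when the equation fails. What fails is independence at contact: spheres in a common tube of width $\eps$ stay in that tube and screen each other.
\item We do not go beyond small $\alpha T$, and we do not give a closed equation for $\hat f_t$ in the collinear case. The bound by $\mathrm{d}x\,\nu_\eps(\mathrm{d}v)$ excludes exactly cold streams whose velocity varies continuously with position.
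\end{enumerate}

\subsection{Method of Proof}
We expand both sides in powers of $\alpha$ and write each coefficient as an integral over initial configurations. Section~\ref{sec-id} does this for the Boltzmann equation, using the familiar expansion in signed binary trees, see for example \cite{Qi}. Section~\ref{sec-emp} does it for the spheres, using the cluster expansion on trajectories of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS2}. The bounds there involve only translations in space, so they need no regularity in $v$. The two integrands agree exactly on configurations without loops.

The new part is section~\ref{sec-conv}. A loop containing a scattered trajectory is negligible for every velocity distribution, so only cycles of the free graph remain. All of these are controlled by $q_4$ through a trace inequality, as in the theory of quasi-random graphs \cite{CGW}. Conversely, triangles and quadrilaterals change the number of spheres without collisions by an amount of definite sign. This computation is in the spirit of the counterexample in \cite{MT}.

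\subsection{Tree Set Up}
A \emph{ray} is a uniform motion $x_a(t)$ with velocity $v_a$, together with a particle label and a birth time. The \emph{free ray} of particle $i$ is $x_i+tv_i$, born at time $0$. Two rays $a,b$ \emph{collide} at a time $s\leq T$ if $s$ is strictly later than both birth times and
\[ x_b(s)-x_a(s)=\eps\omega,\qquad|\omega|=1,\qquad(v_a-v_b)\cdot\omega>0 . \]
The collision \emph{emits} two \emph{scattered rays} $a',b'$. They are born at time $s$ at $x_a(s)$ and $x_b(s)$, have the velocities \eqref{eq-scatter}, and inherit the labels of $a$ and $b$. The rays $a$ and $b$ continue to exist.

\begin{deff}
A ray tree on one label is its free ray. Given ray trees on disjoint label sets $I_1,I_2$ and a collision between a ray of the first and a ray of the second, their union together with the two emitted rays is a ray tree on $I_1\cup I_2$. The collisions used in the construction are the nodes. The pattern of the tree records which rays are used at each step.
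\end{deff}

There are finitely many patterns on a given label set, and by induction every ray has $|v_a|^2\leq W$. Joining each node to its four rays gives a tree in the sense of graph theory. Two distinct rays are therefore connected by a unique path, whose rays $c_1,\dots,c_k$ form their \emph{chain}.

If $k=2$, the two rays cannot collide except at their common node. Indeed, two uniform motions collide at most once, and the distance from an emitted ray to any other ray of its node is non-decreasing after the time of the node. A collision between two rays with $k\geq3$ is called a \emph{loop}. A loop is \emph{free} if its chain consists of free rays, and \emph{scattered} otherwise. A free loop gives a $k$-cycle in the free graph.

Fix a pattern on $\{0,\dots,n\}$ and number its nodes in an order of construction. Let $s_k$ and $\omega_k$ be the time and direction of node $k$, and let $b_k$ be the corresponding value of $[(v_a-v_b)\cdot\omega_k]_+$. At each node we apply lemma~\ref{lem-tube}(1) to the relative translation of the two trees being joined. This parametrises the configurations realising the pattern by $x_0$ and $p=(v_0,\dots,v_n,s,\omega)$, with
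\begin{equation}\label{eq-param}
\mu^n\prod_{i=0}^n\mathrm{d}x_i\,\nu_\eps(\mathrm{d}v_i)=\mathrm{d}x_0\,\sigma_\eps(\mathrm{d}p),\qquad
\sigma_\eps:=\prod_{k=1}^nb_k\dd s_k\dd\omega_k\prod_{i=0}^n\nu_\eps(\mathrm{d}v_i).
\end{equation}
Here $\sigma_\eps$ is restricted to the times $s_k\leq T$ that exceed the birth times of the incoming rays.

The velocity of a ray emitted at node $k$ is a continuous function of the $v_i$ and of $\omega_1,\dots,\omega_k$. The position of any ray is
\begin{equation}\label{eq-pos}
x_a(t)=x_0+y_a(t;p)+\eps\,r_a(\omega),\qquad |r_a|\leq n,
\end{equation}
where $y_a$ and $r_a$ are continuous and independent of $\eps$. The four paths $y_a$ of a node pass through one point at the time of that node. These formulas also make sense for $\eps=0$, and the moment bound gives $\sigma_\eps\to\sigma_0$ weakly. By translation invariance, $x_0$ may be replaced as a free variable by the position of any ray at any fixed time.

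\section{The Idealised Distribution}\label{sec-id}

In this section we solve the Boltzmann equation by a sum over special ray trees, and show that the same sum at positive $\eps$ converges to it. Throughout, $C$ depends only on $d$ and $\beta$. Constants with subscripts may also depend on the indicated quantities and on the fixed parameters, but never on $\eps$. We let $\kappa$ be the volume of the unit ball of $\R^{d-1}$, so that $\int[u\cdot\omega]_+\dd\omega=\kappa|u|$.

\begin{deff}
The free ray of $i$ is a history with root $i$ and sign $+1$, and it is its own terminal ray. Let $h_1,h_2$ be histories on disjoint label sets whose terminal rays $a,b$ collide strictly later than all nodes of $h_1$ and $h_2$. Then $(h_1,h_2,\pm)$ is a history with the root of $h_1$ and with sign $\pm\sgn h_1\sgn h_2$. Its terminal ray is $a'$ for the choice $+$ and $a$ for the choice $-$.
\end{deff}

Let $z_h(t)$ be the position and velocity of the terminal ray. For fixed $t$ and $\psi$, and a label set $I\ni0$, put
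\[ G(Z_I):=\sum_h\sgn h\;\psi(z_h(t)), \]
where the sum runs over the histories on $I$ with root $0$ and all nodes in $[0,t]$. Define signed measures $f_t^{\eps,n}$ by
\begin{equation}\label{eq-idterm}
\langle f_t^{\eps,n},\psi\rangle:=\frac{\mu^n}{n!}\int G(z_0,\dots,z_n)\prod_{i=0}^nf_0^\eps(\mathrm{d}z_i).
\end{equation}
By \eqref{eq-param}, the right hand side is $1/n!$ times a finite sum of terms
\[ \sgn h\int\psi(z_h(t))\prod_i\varphi_\eps(x_i,v_i)\dd x_0\,\sigma_\eps(\mathrm{d}p), \]
each taken over a fixed region of times. We use this form to define $f_t^{0,n}$.

\begin{thm}\label{thm-id}
There are $C_*=C_*(d,\beta)$ and $C_0$ such that $\|f_t^{\eps,n}\|_{TV}\leq C_0(C_*MT)^n$ for all $\eps\geq0$. For each $n$ and $t$ we have $f_t^{\eps,n}\to f_t^{0,n}$ weakly. If $\alpha C_*MT<1$, then $f_t:=\sum_n\alpha^nf_t^{0,n}$ is the unique solution of \eqref{eq-boltz}.
\end{thm}

\begin{lem}\label{lem-hist}
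For fixed $v_0,\dots,v_n$, the sum of $\int\prod_kb_k\dd s_k\dd\omega_k$ over all patterns of histories on $\{0,\dots,n\}$ is at most $C^{n+1}T^nn!\,e^{\beta W/2}$.
\end{lem}
\begin{proof}
List the nodes in order of time. Each is specified by a sign and an ordered pair of the current terminal rays. The sum of the squared speeds of those rays never increases. Summing over the pair and the sign and integrating over $\omega_k$ therefore gives at most $2\kappa nW$, whatever the earlier parameters are. The ordered times contribute $T^n/n!$, so the total is at most $(2e\kappa TW)^n$. Finally $W^n\leq n!\,(2/\beta)^ne^{\beta W/2}$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-id}]
Bound each $\varphi_\eps$ by $1$, keep $x_0\in B_R$, and integrate lemma~\ref{lem-hist} over the velocities. This gives the first bound, even with the weight $e^{\beta|v|^2/2}$, because the terminal velocity satisfies $|v|^2\leq W$. Taking the terminal position as the free variable instead gives $f_t^{0,n}=\mathrm{d}x\,f_t^{0,n}(x,\mathrm{d}v)$, with a bound of the same form for $\sup_x\int(1+|v|)|f_t^{0,n}|(x,\mathrm{d}v)$.

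If $\varphi_\eps=\varphi$ is continuous and independent of $\eps$, the convergence follows from \eqref{eq-pos} and $\sigma_\eps\to\sigma_0$. In general take $\varphi$ from definition~\ref{def-adm}(3). By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq-approx}
\int|\varphi_\eps-\varphi|\,e^{\beta|v|^2/2}\dd x\,\nu_\eps(\mathrm{d}v)\leq(\delta M|B_R|)^{1/2}.
\end{equation}
Replace the factors $\varphi_\eps(x_i,v_i)$ one at a time, using $x_i$ as the free variable. This changes $f_t^{\eps,n}$ by at most $C_n\delta^{1/2}$, both for $\eps=0$ and for small $\eps$. The convergence follows.

Now let $\eps=0$ and split a history at its last node, at time $s$. The two parts have $j+1$ and $k+1$ labels with $j+k=n-1$, and their terminal rays are at the same point at time $s$. There are $n!/(j!k!)$ ways to distribute the labels and choose the second root. The two signs give the two terms of $Q$. Hence
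\[ \langle f_t^{0,n},\psi\rangle=\sum_{j+k=n-1}\int_0^t\langle Q(f_s^{0,j},f_s^{0,k}),\psi_{t-s}\rangle\dd s\quad(n\geq1), \]
while $\langle f_t^{0,0},\psi\rangle=\langle f_0,\psi_t\rangle$. Summing over $n$ shows that $f_t$ is a solution. Uniqueness is lemma~\ref{lem-unique}.
\end{proof}

\section{The Empirical Distribution}\label{sec-emp}

We next expand the mean of $\pi_t^\eps$ and compare its terms with \eqref{eq-idterm}. The expansion follows \cite{BGSS2}. We prove the bounds in full because the velocities have no density.

For a label set $J$ with $H(Z_J)=1$, let $z_i^J(t)$ be the hard-sphere dynamics of $Z_J$ alone. We call $J$ a \emph{cluster} if the graph of collisions of this dynamics on $[0,T]$ is connected. Two disjoint clusters \emph{overlap} if, in their separate dynamics, a sphere of one comes within distance $\eps$ of a sphere of the other during $[0,T]$.

For a partition $\mathcal P$ of the labels into clusters, let
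\[ u(\mathcal P):=\sum_\Gamma(-1)^{\#\text{edges of }\Gamma}, \]
where $\Gamma$ runs over the connected spanning subgraphs of the overlap graph of $\mathcal P$. Penrose's inequality \cite{Pen} states that $|u(\mathcal P)|$ is at most the number of spanning trees of that graph. Let $\Theta(Z)$ be the sum of these numbers of trees over all $\mathcal P$. Writing $J_0$ for the block containing $0$, define
\[ K(Z):=\sum_{\mathcal P}u(\mathcal P)\,\psi(z_0^{J_0}(t)),\qquad
\langle\hat f_t^{\eps,n},\psi\rangle:=\frac{\mu^n}{n!}\int K(z_0,\dots,z_n)\prod_{i=0}^nf_0^\eps(\mathrm{d}z_i). \]

\begin{deff}
A configuration is good if $H=1$ and no ray tree on any subset of its labels has a loop.
\end{deff}

\begin{thm}\label{thm-emp}
After enlarging $C_0$ and $C_*$, we have $\|\hat f_t^{\eps,n}\|_{TV}\leq C_0(C_*MT)^n$. For $\alpha\leq\alpha_0:=(4eC_*MT)^{-1}$ and bounded Borel $\psi$,
\[ \mathbb{E}\langle\pi_t^\eps,\psi\rangle=\sum_{n\geq0}\alpha^n\langle\hat f_t^{\eps,n},\psi\rangle,\qquad
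\operatorname{Var}\langle\pi_t^\eps,\psi\rangle=O\big(\|\psi\|_\infty^2/(\alpha\mu)\big). \]
Moreover $K=G$ on good configurations.
\end{thm}

We break the proof into a volume estimate and a combinatorial identity.

\begin{lem}\label{lem-cluster}
Fix all velocities and one position.
\begin{enumerate}
\item The remaining positions for which $m$ spheres form a cluster have volume at most $e^m(\kappa TW/\mu)^{m-1}$.
\item $\mu^n\int\Theta(z_0,\dots,z_n)\dd x_1\cdots\mathrm{d}x_n\leq C^{n+1}T^nn!\,e^{\beta W/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $s_1<\dots<s_{m-1}$ be the times of the collisions which join two groups not previously connected by collisions. Before $s_k$ the two groups in question move as if isolated. Lemma~\ref{lem-tube}(1) therefore parametrises their relative translation by the colliding pair, $s_k$ and $\omega_k$. By conservation of energy, summing over the pair and integrating over $\omega_k$ gives at most $\kappa mW/\mu$, whatever the earlier parameters are. The volume is thus at most $(\kappa mWT/\mu)^{m-1}/(m-1)!$, and $m^{m-1}/(m-1)!\leq e^m$.

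For (2), write $W_J$ for the value of $W$ on $J$. We use lemma~\ref{lem-tube}(2), $\eps\leq T$ and $|v-w|\leq(1+|v|^2)(1+|w|^2)$. They show that the relative translations for which two given clusters $J,J'$ overlap have volume at most $CTW_JW_{J'}/\mu$.

Fix a partition with $k+1$ blocks. For each spanning tree on the blocks, integrate the translations of the blocks starting from the leaves, and then apply (1) inside each block. By Cayley's formula, the sum over trees of $\prod_{\text{edges}}W_JW_{J'}$ equals $W^{k-1}\prod_JW_J$. So the partition contributes at most
\[ C^{n+1}T^n\,W^{k+1}\prod_JW_J^{|J|}\leq C^{n+1}T^n\,(k+1)!\,\Big(\prod_J|J|!\Big)\,e^{\beta W/2}, \]
where we used $y^j\leq j!\,(4/\beta)^je^{\beta y/4}$ and enlarged $C$. The sum of $(k+1)!\prod_J|J|!$ over partitions with $k+1$ blocks is $(n+1)!\binom nk$. Summing over $k$ gives (2).
\end{proof}

\begin{lem}\label{lem-exact}
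If $Z_I$ is good and $0\in I$, then $\psi(z_0^I(t))=\sum_{0\in J\subset I}G(Z_J)$.
\end{lem}
\begin{proof}
Start from the free rays, and join two ray trees whenever a ray of one collides with a ray of the other. This ends with a forest in which, since there are no loops, every collision between two rays is a node. By induction, all rays and nodes of all histories belong to this forest. The same holds for the rays along which the spheres really move.

Suppose that the terminal rays $a,b$ of two histories collide strictly later than all their nodes. We claim that the histories have disjoint label sets. Otherwise they share a free ray, and $a$ is connected to $b$ through nodes of the two histories. This is impossible, because the only path from $a$ to $b$ passes through the node at which they collide.

For a ray $a$ let $m_t(a)$ be the sum of the signs of all histories with terminal ray $a$ and nodes in $[0,t]$. By the claim, a node at time $s$ with incoming rays $a,b$ increases $m(a')$ and $m(b')$, and decreases $m(a)$ and $m(b)$, by exactly
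\[ m_{s^-}(a)\,m_{s^-}(b). \]
Suppose that just before $s$ the function $m$ is the indicator of the rays followed by the spheres. Then this product is $1$ if the node is a real collision and $0$ otherwise. By regularity there is at most one real collision at time $s$, so $m$ is again that indicator just after $s$. This holds at time $0$, and hence at all times. Summing $m_t(a)\psi(x_a(t),v_a)$ over the rays with label $0$ gives the result.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-emp}]
The bound follows from $|K|\leq\|\psi\|_\infty\Theta$ and lemma~\ref{lem-cluster}(2).

The number of partitions of $Z$ into pairwise non-overlapping clusters is $H(Z)$. For such a partition the true dynamics is the union of the dynamics of the blocks. Write the condition of no overlap as a product of factors $1-\one\{J,J'\text{ overlap}\}$, expand it, and group the terms by connected components. This gives
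\[ H(Z)\,e^{\lambda\sum_i\psi(z_i(t))}=\sum_{\{I_1,\dots,I_r\}}\prod_{j=1}^rU_\lambda(Z_{I_j}),\qquad
U_\lambda:=\sum_{\mathcal P}u(\mathcal P)\prod_{J\in\mathcal P}e^{\lambda\sum_{i\in J}\psi(z_i^J(t))}, \]
where the first sum runs over all set partitions of the labels.

For complex $\lambda$ with $|\lambda|\|\psi\|_\infty\leq1$ we have $|U_\lambda|\leq e^m\Theta$ on $m$ labels. Hence
\[ \Lambda(\lambda):=\sum_{m\geq1}\frac{(\alpha\mu)^m}{m!}\int U_\lambda\dd(f_0^\eps)^{\otimes m} \]
converges absolutely and is $O(\alpha\mu)$. The exponential formula yields
\[ \mathbb{E}\exp\Big(\lambda\sum_i\psi(z_i(t))\Big)=\exp\big(\Lambda(\lambda)-\Lambda(0)\big). \]
The formula for the mean follows by computing $\Lambda'(0)$ and using the symmetry of the labels. The variance bound follows from Cauchy's estimate for $\Lambda''(0)$.

Finally let $H(Z_I)=1$ and apply the same expansion to $\psi(z_0^I(t))$. If $J$ is the union of the component containing $0$, the remaining factors sum to $H(Z_{I\setminus J})=1$. Therefore
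\begin{equation}\label{eq-moebius}
\psi(z_0^I(t))=\sum_{0\in J\subset I}K(Z_J).
\end{equation}
Sub-configurations of good configurations are good. So lemma~\ref{lem-exact} and M\"obius inversion give $K=G$ on them.
\end{proof}

\section{Convergence}\label{sec-conv}

By theorems~\ref{thm-id} and~\ref{thm-emp}, it remains to study the differences
\[ \Delta_t^{\eps,n}:=\hat f_t^{\eps,n}-f_t^{\eps,n} \]
for fixed $n$. They come only from configurations which are not good. We first identify those that can matter, then compute their effect, and finally evaluate $q_4$ for the data of theorems~\ref{thm-fixed} and~\ref{thm-beams}.

\subsection{Loops}
A family of sets $N_\eps$ of configurations of $m$ particles is \emph{negligible} if
\[ \mu^{m-1}(f_0^\eps)^{\otimes m}(N_\eps)\to0 . \]
A \emph{track} on a label set $J$ is a ray of a ray tree on $J$ or, if $J$ is a cluster, the trajectory of one of its spheres. A configuration on $I$ is \emph{linked} if, for every non-empty $I'\subsetneq I$, a track on some subset of $I'$ comes within distance $\eps$ of a track on some subset of $I\setminus I'$.

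\begin{lem}\label{lem-link}
Fix the number $m$ of particles.
\begin{enumerate}
\item If $\Theta(Z)\neq0$, or if there is a ray tree on all labels, then $Z$ is linked.
\item $\sup_\eps\mu^{m-1}(f_0^\eps)^{\otimes m}(Z\text{ linked},\,W>r)\to0$ as $r\to\infty$.
\item If $N_\eps$ is negligible, then so is the set of linked configurations with a sub-configuration in $N_\eps$.
\end{enumerate}
\end{lem}
\begin{proof}
For a ray tree, consider the first step of its construction which produces a label set meeting both $I'$ and $I\setminus I'$. The two rays used at that step are the required tracks.

If $\Theta\neq0$, take a partition into clusters with connected overlap graph. If no block meets both sides, two blocks on opposite sides overlap. If a block $J$ meets both, consider its first collision between the two sides. Until then $J\cap I'$ and $J\setminus I'$ move as if isolated, so the two spheres follow tracks on clusters contained in these sets. This proves (1).

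Now fix all velocities and the positions in a non-empty set $I'$. In a linked configuration we can exhaust $I$ by successively adding sets $J$, each carrying a track which comes within $\eps$ of a track on labels already present. By lemma~\ref{lem-cluster}(1) or \eqref{eq-param}, the relative positions within $J$ have volume at most $C_m(W/\mu)^{|J|-1}$. By lemma~\ref{lem-tube}(2), the translation of $J$ contributes at most $C_mW/\mu$. The number of combinatorial choices is bounded, so the positions outside $I'$ have volume at most
\begin{equation}\label{eq-ext}
C_m(W/\mu)^{|I\setminus I'|}.
\end{equation}
Taking $I'$ to be a single label gives (2). For (3), use (2) where $W>r$ and \eqref{eq-ext} where $W\leq r$.
\end{proof}

A line $\ell$ is \emph{charged} if $\nu_0\otimes\nu_0$ gives positive mass to $\{(v,w)\in\ell\times\ell:v\neq w\}$. These sets are disjoint for different lines, so there are at most countably many charged lines. On any other line, $\nu_0$ is zero or a single atom.

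\begin{lem}\label{lem-loop}
Fix a pattern and two of its rays with chain $c_1,\dots,c_k$, $k\geq3$. Let $N_\eps$ be the set of parameters $p$ for which they collide. There is a closed set $F$ such that
\begin{equation}\label{eq-port}
\limsup_{\eps\to0}\sigma_\eps(N_\eps\cap Y)\leq\sigma_0(F\cap Y)\quad\text{for all closed }Y,
\end{equation}
and $\sigma_0(N_\eps\setminus F)\to0$. Moreover:
\begin{enumerate}
\item If the chain contains a scattered ray, then $\sigma_0(F)=0$.
\item If the chain is free, then for $\sigma_0$-almost every $p\in F$ its velocities lie on one charged line.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\rho(p)$ be the minimum of $|y_{c_1}(t;p)-y_{c_k}(t;p)|$ over $t$ between the later of the two birth times and $T$, and let $F:=\{\rho=0\}$. The function $\rho$ is continuous, and $\rho\leq(2n+1)\eps$ on $N_\eps$ by \eqref{eq-pos}. This gives $\sigma_0(N_\eps\setminus F)\to0$. It also gives \eqref{eq-port}, by the portmanteau theorem for the closed sets $Y\cap\{\rho\leq\eta\}$ as $\eta\to0$.

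Let $w_j$ be the velocity of $c_j$, and let $\tau_j$ be the time of the node between $c_j$ and $c_{j+1}$. Then
\[ y_{c_1}(t)-y_{c_k}(t)=\sum_{j=1}^{k-1}(t-\tau_j)(w_j-w_{j+1}). \]
On $F$ we therefore have $\sum_j\tau_j(w_j-w_{j+1})\in\R(w_1-w_k)$. The $\tau_j$ are distinct integration variables and the $w_j$ do not depend on them. So this is a null condition unless every $w_j-w_{j+1}$ lies in $\R(w_1-w_k)$. Since $d\geq2$, the four velocities at a node are almost everywhere distinct. We conclude that almost everywhere on $F$
\begin{equation}\label{eq-coll}
w_1,\dots,w_k\text{ lie on a line, and }w_j\neq w_{j+1}\text{ for all $j$ modulo $k$.}
\end{equation}

To prove (1), take the last node in the order of construction which emits a ray of the chain. Let $s$ be its time, $\omega$ its direction and $a,b$ its incoming rays. The velocities of $a'$ and $b'$ are antipodal points of the sphere $\Sigma$ with diameter $[v_a,v_b]$, and each takes any given value only for a null set of $\omega$. The other velocities in the chain do not depend on $\omega$. If two of them differ, they determine the line in \eqref{eq-coll}. This line meets $\Sigma$ in at most two points, so \eqref{eq-coll} is a null condition.

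Otherwise all other rays of the chain have a common velocity $\bar v$, so no two of them are adjacent modulo $k$. As $k\geq3$, both $a'$ and $b'$ belong to the chain, and some other ray $e$ is adjacent to both. The line in \eqref{eq-coll} passes through $\bar v$ and the centre of $\Sigma$. This is again a null condition, unless $\bar v$ is the centre. In that case, for some $y$ and some $h\neq0$,
\[ y_{a'}(t)-y_e(t)=y+(t-s)h,\qquad y_{b'}(t)-y_e(t)=y-(t-s)h . \]
Each expression vanishes at some time $t\geq s$, which forces both times to equal $s$. At least one of these two meetings is a node of the chain. It is not the node emitting $a'$ and $b'$, because $\bar v\notin\Sigma$. So two different nodes have the same time, which is a null condition. This proves (1).

In case (2) the $w_j$ are initial velocities of distinct particles. Suppose that the line in \eqref{eq-coll} is not charged. Since $k\geq3$, for each $j$ the line is determined by the velocities other than $w_j$. By Fubini's theorem, outside a null set every $w_j$ is then an atom of $\nu_0$. But $w_1\neq w_2$, so the line is charged, a contradiction.
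\end{proof}

\begin{lem}\label{lem-trace}
If $q_4(\eps)\to0$, then $q_k(\eps)\to0$ for every $k\geq3$.
\end{lem}
\begin{proof}
By lemma~\ref{lem-link}(2) it suffices to consider the part $q_{k,r}$ of \eqref{eq-qk} with all speeds at most $r$. Regard $A$ as a symmetric Hilbert-Schmidt operator on $L^2(\mu\one_{\{|v|\leq r\}}f_0^\eps)$, so that $\tr A^k=\mu\,q_{k,r}$. By lemma~\ref{lem-tube}(1), its row integrals are at most $C_r$. Hence $\|A\|\leq C_r$ and $\tr A^2\leq C_r\mu$. The spectral theorem gives
\[ |\tr A^3|\leq(\tr A^2\,\tr A^4)^{1/2},\qquad|\tr A^k|\leq\|A\|^{k-4}\tr A^4\quad(k\geq4). \]
Since $\tr A^4\leq\mu q_4=o(\mu)$, the result follows.
\end{proof}

\begin{prop}\label{prop-reduce}
For each $n$ there is a negligible set, independent of $t$ and $\psi$, outside which $K(z_0,\dots,z_n)=G(z_0,\dots,z_n)$ unless the configuration is linked and its free graph contains a cycle.
\end{prop}
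\begin{proof}
If the configuration is not linked, then $K=G=0$ by lemma~\ref{lem-link}(1). If it is good, then $K=G$ by theorem~\ref{thm-emp}. Any other configuration contains a pair with $|x_i-x_j|\leq\eps$, a scattered loop or a free loop. The first set of pairs is negligible because $\mu\eps^d\to0$. The configurations carrying a scattered loop in a ray tree on all their labels are negligible by \eqref{eq-param} and lemma~\ref{lem-loop}(1). Now apply lemma~\ref{lem-link}(3).
\end{proof}

\subsection{The effect of free cycles and the proof of theorem~\ref{thm-main}}

\begin{prop}\label{prop-defect}
For every $\delta>0$ there is a continuous function $\chi=\chi(v)$ with values in $[0,1]$ such that
\[ \langle\Delta_T^{\eps,2},\chi\rangle\leq-\tfrac13q_3(\eps)+\delta+o(1) \]
and, provided that $q_3(\eps)\to0$,
\[ \langle\Delta_T^{\eps,3},\chi\rangle\geq\tfrac18q_4(\eps)-\delta-o(1). \]
\end{prop}
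\begin{proof}
For $n=2$ let $\mathcal C$ be the set of configurations whose free graph is a triangle. For $n=3$ let it be the set whose free graph is a four-cycle without chords. The functions $K$ and $G$ are bounded by $C_n\|\psi\|_\infty$. By proposition~\ref{prop-reduce}, only $\mathcal C$ contributes to $\Delta_T^{\eps,n}$, up to $o(1)$. For $n=3$ this uses $q_3\to0$ and lemma~\ref{lem-link}(3).

Any two edges of a connected graph lie in a spanning tree, and a spanning tree of the free graph defines a ray tree. So lemma~\ref{lem-loop}(1) allows us to assume on $\mathcal C$ that a ray emitted by two free rays collides neither with a free ray nor with another such emitted ray. We may also assume that $H=1$ and that the times $t_{ij}$ of the edges are distinct. Then, in every sub-configuration, each sphere has at most one collision. In a history, only the last node can have the sign $+$.

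Let $S(J):=1$ if sphere $0$ has no collision during $[0,T]$ in the dynamics of $\{0\}\cup J$, and $S(J):=0$ otherwise. The histories with only minus signs correspond to the spanning trees of the free graph in which the times increase along every path towards $0$. Let $N$ be their number. By \eqref{eq-moebius}, for $\psi=\chi(v)\geq0$,
\begin{equation}\label{eq-D}
K-G=\chi(v_0)D+O\Big(\sum_j\chi(v_{0j}')\Big),\qquad D:=\sum_{J\subset\{1,\dots,n\}}(-1)^{n-|J|}S(J)-(-1)^nN .
\end{equation}
Here $j$ runs over the neighbours of $0$, and $v'_{0j}$ is the velocity of $0$ after the collision of the free rays $0$ and $j$.

For a triangle, the sum over $J$ is $1+\one\{t_{12}<\min(t_{01},t_{02})\}$, while $N=1+\one\{t_{12}<t_{01}\}+\one\{t_{12}<t_{02}\}$. Thus
\[ D=-\one\{t_{12}<\max(t_{01},t_{02})\}. \]
By the symmetry of the three edges,
\begin{equation}\label{eq-D2}
\frac{\mu^2}{2!}\int_{\mathcal C}D\dd(f_0^\eps)^{\otimes3}=-\tfrac13q_3 .
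\end{equation}

For the cycle $0,1,2,3$, the only values of $S$ that can be non-zero are
\[ S(\emptyset)=S(\{2\})=1,\quad S(\{1,2\})=\one\{t_{12}<t_{01}\},\quad S(\{2,3\})=\one\{t_{23}<t_{03}\}. \]
The four spanning trees give
\[ N=\one\{t_{12}<t_{01}\}+\one\{t_{23}<t_{03}\}+\one\{t_{23}<t_{12}<t_{01}\}+\one\{t_{12}<t_{23}<t_{03}\}. \]
Therefore
\[ D=\one\{t_{23}<t_{12}<t_{01}\}+\one\{t_{12}<t_{23}<t_{03}\}\geq\one\{t_{12}<t_{01},\ t_{23}<t_{03}\}. \]
To integrate this, set
\[ m_\pm(z_0,z_2):=\mu\int A(z_0,z_1)A(z_1,z_2)\one\{\pm(t_{01}-t_{12})>0\}\,f_0^\eps(\mathrm{d}z_1). \]
Exchanging $z_0$ and $z_2$ exchanges $m_+$ and $m_-$, so
\[ q_4=\mu\int(m_++m_-)^2\dd(f_0^\eps)^{\otimes2}\leq4\mu\int m_+^2\dd(f_0^\eps)^{\otimes2}. \]
There are three labelled four-cycles, and cycles with a chord are negligible. Hence
\begin{equation}\label{eq-D3}
\frac{\mu^3}{3!}\int_{\mathcal C}D\dd(f_0^\eps)^{\otimes4}\geq\tfrac18q_4-o(1).
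\end{equation}

It remains to choose $\chi$. Parametrise each cycle by a spanning path, and let $F$ be the corresponding set from lemma~\ref{lem-loop}. By part (2) of that lemma, given $\delta'>0$ there is a finite union $L$ of lines such that $\sigma_0(F\cap\{v_0\notin L\})\leq\delta'$ for all these finitely many patterns. Let $\chi=1$ where $\dist(v,L)\leq\eta$ and $\chi=0$ where $\dist(v,L)\geq2\eta$. By \eqref{eq-port}, replacing $\chi(v_0)$ by $1$ in \eqref{eq-D} costs at most $C_n\delta'+o(1)$, for every $\eta>0$.

For the error term in \eqref{eq-D}, use a spanning path containing the edge $0j$. Its contribution is at most $C_n\sigma_0(\dist(v_{0j}',L)\leq2\eta)+o(1)$. As $\eta\to0$, this measure tends to $\sigma_0(v'_{0j}\in L)=0$, because a sphere meets $L$ in a finite set. We choose $\delta'$ and then $\eta$ small, and conclude by \eqref{eq-D2} and \eqref{eq-D3}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-main}]
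Take $\alpha_0$ from theorem~\ref{thm-emp}. Existence and uniqueness are contained in theorem~\ref{thm-id}. Since the variance tends to zero, these two theorems show that $\pi_t^\eps\to f_t$ if and only if
\begin{equation}\label{eq-series}
\sum_{n\geq0}\alpha^n\langle\Delta_t^{\eps,n},\psi\rangle\to0\quad\text{for all bounded continuous }\psi .
\end{equation}
The series converge uniformly in $\eps$ for complex $|\alpha|\leq2\alpha_0$.

Assume (a). By lemmas~\ref{lem-trace} and~\ref{lem-link}(3), the linked configurations containing a free cycle are negligible. By proposition~\ref{prop-reduce}, each term in \eqref{eq-series} tends to zero. This proves (b), and (b) clearly implies (c).

Assume (c). For $t=T$ and fixed $\psi$, the functions of $\alpha$ in \eqref{eq-series} form a normal family on $|\alpha|<2\alpha_0$. Every limit point vanishes on an infinite subset of $(0,\alpha_0]$, and hence identically. So $\langle\Delta_T^{\eps,n},\psi\rangle\to0$ for all $n$ and $\psi$. The first inequality of proposition~\ref{prop-defect} now gives $q_3\to0$, and the second then gives $q_4\to0$.
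\end{proof}

\subsection{Collinear data and the proofs of theorems~\ref{thm-fixed} and~\ref{thm-beams}}
Let $f_0^\eps$ be as in theorem~\ref{thm-beams}, for now without assuming that $f_0$ is collinear. Fixed data correspond to $\zeta_\eps=0$. We describe a particle by $(x,v,\xi)$, so that its velocity is $v+\zeta_\eps\xi$.

Let $\mathcal S$ be a Borel set of pairs of velocities. Let $\mathcal E_\eps(\mathcal S,r)$ be $\mu$ times the integral of $A$ over pairs of particles with $(v,w)\in\mathcal S$ and with both vectors $\xi$ of length at most $r$. Lemma~\ref{lem-tube}(1), the continuity of translations in $L^1(\R^d)$ and dominated convergence give
\begin{equation}\label{eq-edges}
\mathcal E_\eps(\mathcal S,r)\to\kappa\,\mathbb{P}(|\xi|\leq r)^2\int_0^T\!\!\int_{\R^d}\!\int_{\mathcal S}|v-w|\,g_s(x,\mathrm{d}v)\,g_s(x,\mathrm{d}w)\dd x\dd s .
\end{equation}

\begin{lem}\label{lem-lower}
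If $f_0$ is collinear and $\zeta_\eps=O(\eps)$ along a sequence $\eps\to0$, then $\liminf q_4(\eps)>0$ along that sequence.
\end{lem}
\begin{proof}
Choose $\ell$ with $\gamma(\ell)>0$, and choose $r$ with $\mathbb{P}(|\xi|\leq r)>0$. Let $\mathfrak m$ be $\mu$ times the distribution of the particles, restricted to $v\in\ell$ and $|\xi|\leq r$. By \eqref{eq-edges}, $\int A\dd\mathfrak m^{\otimes2}\geq c_1\mu$ for some $c_1>0$ and all small $\eps$.

Project the initial positions onto the hyperplane orthogonal to the direction of $\ell$. Relative velocities have projections of size $O(\eps)$, so the two ends of an edge project to points at distance $O(\eps)$. Cover the projection of $B_R$ by $O(\mu)$ disjoint cubes of side $\eps$. Let $X_j$ be the set of particles projecting into cube $j$, and let $Y_j$ be the set projecting into its $O(\eps)$-neighbourhood. Then $\mathfrak m(X_j)$ and $\mathfrak m(Y_j)$ are $O(1)$, and the numbers $e_j:=\int_{X_j\times Y_j}A\dd\mathfrak m^{\otimes2}$ satisfy $\sum_je_j\geq c_1\mu$.

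Two applications of the Cauchy-Schwarz inequality show that the four-cycles alternating between $X_j$ and $Y_j$ have mass at least $e_j^4/(\mathfrak m(X_j)\mathfrak m(Y_j))^2$. The $X_j$ are disjoint, so by H\"older's inequality
\[ \mu\,q_4\geq c_2\sum_je_j^4\geq c_3\,\mu^{-3}\Big(\sum_je_j\Big)^4\geq c_4\,\mu \]
with positive constants independent of $\eps$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-fixed}]
By lemma~\ref{lem-limit} and theorem~\ref{thm-emp}, $\langle\pi_t^\eps,\psi\rangle$ converges in probability to a constant for every bounded continuous $\psi$. The mean measures are tight. Indeed, we have $|x|+|v|\leq R+(1+T)W$ along every track, and lemma~\ref{lem-cluster}(2) allows this weight. So the limits define a measure $\hat f_t$.

If $f_0$ is collinear, then (a) fails by lemma~\ref{lem-lower}. Hence (c) fails, which is the last assertion.

Suppose that $f_0$ is not collinear. Here $\sigma_\eps=\sigma_0$, so by lemma~\ref{lem-loop} the four-cycles whose velocities do not lie on a charged line contribute $o(1)$ to $q_4$. By lemma~\ref{lem-link}(2) we may restrict to $W\leq r$. Let $\mathcal S$ be the set of pairs of velocities on a common charged line. By \eqref{eq-ext}, the remaining cycles contribute at most $C_r\mathcal E_\eps(\mathcal S,\infty)$. By \eqref{eq-edges}, this tends to $C_r\kappa\sum_\ell\gamma(\ell)=0$. Thus (a) holds, and theorem~\ref{thm-main} gives $\hat f_t=f_t$.
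\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-beams}]
Let $\nu_\eps$ be the convolution of $\nu_0$ with the law of $\zeta_\eps\xi$. Then (1) and (2) of definition~\ref{def-adm} hold with $\beta/2$ in place of $\beta$ and a larger $M$. For (3), take a continuous compactly supported $\varphi$ within $\delta/2$ of $\varphi_0$ in $L^1(\mathrm{d}x\,\nu_0)$. Convolution does not increase this error. By uniform continuity, convolution commutes with multiplication by $\varphi$ up to $o(1)$ in total variation. So the family is admissible.

If $\zeta_\eps/\eps$ does not tend to infinity, then (a) fails by lemma~\ref{lem-lower}. Suppose that $\zeta_\eps/\eps\to\infty$. Parametrise a four-cycle by the path $0,1,2,3$, with node times $s_1,s_2,s_3$. By lemma~\ref{lem-link}(2) we may assume that all speeds are at most $r$. The separation of the free rays $3$ and $0$ at time $s_3$ is
\[ y=(s_3-s_1)(v_1-v_0)+(s_3-s_2)(v_2-v_1)+\eps(\omega_1+\omega_2+\omega_3), \]
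and it does not depend on $v_3$.

Fix $\eta>0$. The condition $|y|<\eta$ confines $s_1$ to an interval of length $2\eta/|v_1-v_0|$. Since $b_1\leq|v_1-v_0|$, it contributes at most $C_r\eta$. If $|y|\geq\eta$ and the rays $3$ and $0$ collide, then $v_3$ lies within distance $2r\eps/\eta$ of the line $v_0+\R y$. The $\nu_\eps$-measure of such velocities is at most
\[ M\sup_\ell\mathbb{P}\big(\dist(\xi,\ell)\leq2r\eps/(\eta\zeta_\eps)\big), \]
which tends to zero because $\xi$ has a density. Letting $\eps\to0$, then $\eta\to0$ and then $r\to\infty$ proves (a).
\end{proof}

\section{Auxiliary Results}\label{sec-aux}

\begin{lem}\label{lem-tube}
Let $a,b$ be continuous piecewise linear paths in $\R^d$, defined on a subinterval of $[0,T]$.
\begin{enumerate}
\item The translations $y$ for which $b+y$ reaches distance $\eps$ from $a$ while strictly approaching are covered by $y=a(s)-b(s)+\eps\omega$, with Jacobian $\eps^{d-1}[(\dot a-\dot b)(s)\cdot\omega]_+$. For uniform motions this parametrisation is one-to-one where the Jacobian is positive.
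\item The translations for which $b+y$ comes within distance $\eps$ of $a$ have volume at most $|B_1|\eps^d+\kappa\eps^{d-1}\int|\dot a-\dot b|\dd s$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the usual collision cylinder: the derivative in $s$ has component $(\dot a-\dot b)\cdot\omega$ normal to the sphere of radius $\eps$. For (2), apart from a null set, either the paths start within distance $\eps$ or (1) applies.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-regular}]
By \cite{BFK}, the number of binary collisions of $m$ equal spheres in $\R^d$ is bounded in terms of $m$ alone. A configuration which is not regular therefore has a first singular event, after finitely many regular collisions. Fix the sequence of colliding pairs. It is realised on an open set of initial positions $X\in\R^{dm}$. Let $\Phi(X,t)$ be the position obtained by free flight after the last of these collisions.

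Consider a variation $(\delta X,\delta V)$ with $\delta V(0)=0$. In free flight, $\delta X\cdot\delta V$ has derivative $|\delta V|^2$. At a collision, $\delta X$ is reflected and $\delta X\cdot\delta V$ does not decrease, since the excluded set $\{|x_i-x_j|\leq\eps\}$ is convex. This is the standard dispersing property \cite{Sin}. Hence $|\delta X(t)|\geq|\delta X(0)|$, and $\Phi$ is a submersion.

Simultaneous contact of two pairs has codimension two. Its preimage under $\Phi$ therefore projects to a null set of $X$. A grazing contact is a critical point of the projection $(X,t)\mapsto X$ on the hypersurface $\{|\Phi_i-\Phi_j|=\eps\}$. By Sard's theorem these also give a null set.
\end{proof}

\begin{lem}\label{lem-unique}
Equation \eqref{eq-boltz} has at most one solution in the sense of definition~\ref{def-sol}.
\end{lem}
\begin{proof}
Let $f,\tilde f$ be solutions and let $D(t):=\|f_t-\tilde f_t\|_{TV}$. Use the bilinearity of $Q$ and $|v-w|\leq(1+|v|)(1+|w|)$. For every $r\geq1$ this gives
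\[ D(t)\leq C_1\int_0^t\!\!\int(1+|v|)\dd|f_s-\tilde f_s|\dd s\leq C_2\int_0^t\big(rD(s)+e^{-\beta'r^2/2}\big)\dd s, \]
with constants depending on the two solutions but not on $r$. By Gronwall's inequality, $D(t)\leq C_2T\exp(C_2rT-\beta'r^2/2)$. Now let $r\to\infty$.
\end{proof}

\begin{lem}\label{lem-limit}
If the data do not depend on $\eps$, then $\langle\hat f_t^{\eps,n},\psi\rangle$ converges as $\eps\to0$, for all $n$, all $t$ and all bounded continuous $\psi$.
\end{lem}
\begin{proof}
By \eqref{eq-approx} and lemma~\ref{lem-cluster}(2) we may assume that $\varphi_0$ is continuous. By the same lemma and dominated convergence, it suffices to show that for fixed velocities the bounded function
\[ \mathcal I(\eps):=\eps^{-(d-1)n}\int_{B_R^{n+1}}K\prod_{i=0}^n\varphi_0(x_i,v_i)\dd x_0\cdots\mathrm{d}x_n \]
converges. Only values of $\psi$ on a compact set occur. By uniform approximation, and lemma~\ref{lem-cluster}(2) once more, we may take $\psi$ and the functions $\varphi_0(\cdot,v_i)$ to be polynomials.

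The number of collisions is bounded independently of $\eps$ by \cite{BFK}, and each collision time solves a quadratic equation. The integrand, set to zero on the discarded null set, is therefore a bounded semialgebraic function of $(\eps,x_0,\dots,x_n)$. Its integral is a difference of volumes of two bounded semialgebraic families.

By \cite{CLR}, such a volume is a polynomial in globally subanalytic functions of $\eps$ and their logarithms. So $\mathcal I$ is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DMM}. A definable function of one variable is monotone on some interval $(0,\eps_1)$. Being bounded, $\mathcal I$ converges.
\end{proof}

\end{document}
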